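\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{main}{Main Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bi}{{\bar\imath}}

\title{Arbitrary spectral types and multiplicities for actions of free groups and tree groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is shown that the Markov operator of a free probability preserving action of a free group of finite rank at least $2$ can have any maximal spectral type of full support without atoms at the endpoints, together with any multiplicity function. Consequently, every unitary representation of the automorphism group of a regular tree of degree at least $3$ that has full support, has no one-dimensional subrepresentations and contains each discrete series representation infinitely often is the Koopman representation of a free {\it mixing} action.
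\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let a locally compact group $G$ act on a standard probability space $(X,\mu)$ by measure preserving transformations. By the {\it Koopman representation} we mean the associated unitary representation on $L^2_0(X,\mu)=L^2(X,\mu)\ominus\mathbb C$. For $G$ of type I it is determined by a measure class on the unitary dual, the maximal spectral type, and by a multiplicity function. This leads to two problems.
\begin{itemize}
\item[{\bf (Pr1)}] Which sets occur as sets of essential values of the multiplicity function?
\item[{\bf (Pr2)}] Which pairs (spectral type, multiplicity function) occur? In other words, which unitary representations are Koopman?
\end{itemize}

For $G=\mathbb Z$, problem (Pr1) has a long history: see \cite{Ro}, \cite{KwL}, \cite{Ry}, \cite{Ag} and the surveys \cite{Da2}, \cite{KaL}. Our starting point is Danilenko's theorem \cite{Da1} that each subset of $\mathbb N$ containing $1$ or $2$ is realized by a mixing transformation. In these constructions the spectral type is not prescribed.

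The {\it spectral realization problem} (Pr2) is much harder. The single case of simple Lebesgue spectrum is Banach's problem, whose solution appeared only in the recent preprint \cite{Op}. Moreover, for $\mathbb Z$ there are obstructions beyond symmetry and full support:
\begin{itemize}
\item[---] the eigenvalues of an ergodic transformation are simple and form a group;
\item[---] by the Foia\c s--Str\u atil\u a theorem \cite{FS}, if a continuous measure $\sigma$ on a Kronecker set occurs in the spectrum of an ergodic transformation, then there is a Gaussian factor, and hence $\sigma*\sigma$ occurs too.
\end{itemize}
We show that no such obstructions remain when the line is replaced by a tree.

Fix $d\ge3$ and an involution $i\mapsto\bi$ of $\{1,\dots,d\}$. Put $q=d-1$ and
$$
\Gamma=\langle s_1,\dots,s_d\mid s_is_{\bi}=1\rangle .
$$
The Cayley graph of $\Gamma$ is the $d$-regular tree. If the involution has no fixed points, $\Gamma$ is free of rank $d/2$. An action of $\Gamma$ is a family of transformations with $T_{\bi}=T_i^{-1}$. Its (unnormalized) {\it Markov operator} is
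$$
\Delta f=f\circ T_1+\dots+f\circ T_d .
$$

Let $\mathbb G$ be the group of all automorphisms of this tree. It is of type I. Its dual consists of the spherical representations, parametrized by $[-d,d]$, and of a countable discrete series (\cite{Ol}, \cite{FN}).

\begin{main}
{\rm(i)} Let $A$ be a self-adjoint operator in a separable Hilbert space. Suppose that its spectrum is $[-d,d]$ and that $\pm d$ are not eigenvalues. Then there is a free ergodic action of $\Gamma$ such that $\Delta\restriction L^2_0(X,\mu)$ is unitarily equivalent to $A$.

{\rm(ii)} Let $\pi$ be a unitary representation of $\mathbb G$ in a separable Hilbert space. Suppose that $\pi$ weakly contains every irreducible representation, has no one-dimensional subrepresentations, and contains each discrete series representation with infinite multiplicity. Then $\pi$ is unitarily equivalent to the Koopman representation of a free mixing action of $\mathbb G$.
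\end{main}

Thus one may prescribe any measure class of full support on $(-d,d)$ and, at the same time, any measurable multiplicity function with values in $\mathbb N\cup\{\infty\}$. Every non-empty set of multiplicities occurs over every such spectral type. Simple Lebesgue spectrum and pure point spectrum with an arbitrary countable dense set of eigenvalues are special cases. The obstructions above show that (i) is false for $d=2$.

It is easy to realize $A$ as a {\it direct summand} of $\Delta$ by a Gaussian process; for spectral measures of invariant processes on trees see Backhausz and Vir\'ag \cite{BV}. The difficulty is to have nothing else in the spectrum. Spectra of Markov operators have been computed for particular actions (see \cite{DG} and references therein). We know of no earlier result, for any non-compact group, which realizes all spectral types of full support with all multiplicity functions.

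We look for a process, indexed linearly by the space of $A$, such that {\it every square integrable function of the process is an affine function of it}. The tools that we borrow are:
\begin{itemize}
\item[$\bullet$] eigenvector processes, their marginals on stars and edges, and their smoothing by Gaussian waves, as in Backhausz and Szegedy \cite{BS};
\item[$\bullet$] Mehler's formula and Nelson's hypercontractivity theorem \cite{Ja};
\item[$\bullet$] Lindeberg's replacement method and the Combes--Thomas estimate \cite{CT};
\item[$\bullet$] the principle, used in \cite{Da1} after Ryzhikov, that a spanning property can be carried to the limit of a sequence of systems.
\end{itemize}

The paper is organized as follows. Section 1 introduces finite dimensional models of an action, called exact star laws. In Section 2 we correct an almost exact law to an exact one at a cost that is only polynomial in the dimension. In Sections 3 and 4 we make a given function almost affine by adding $O(k)$ coordinates. The resulting error of exactness is exponentially small in $k$, so Section 2 removes it. Section 5 moves the new eigenvalues to the prescribed places and proves the Main Theorem. The cases that remain open are listed in Section 6.

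\section{Modules and star laws}

A {\it module} is a real Hilbert space $W$ with an orthogonal projection $P$ and an orthogonal involution $J$. An action of $\Gamma$ gives the module $\mathcal H=L^2(X\times\{1,\dots,d\})$, where the {\it colours} $1,\dots,d$ have weight $1/d$ each and
$$
(Pf)_i=\frac1d\sum_jf_j,\qquad (Jf)_i=f_{\bi}\circ T_i .
$$
Here $P\mathcal H=L^2(X)$, and $d\,PJP=\Delta$ on this subspace.

A finite dimensional module is {\it proper} if $\|PJP\|<1$. Diagonalizing $PJP$, we see that a proper module is an orthogonal sum of {\it blocks} of two kinds. The {\it planes} have a parameter $t\in(-1,1)$ and
$$
P=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad
J=\begin{pmatrix}t&\sqrt{1-t^2}\\ \sqrt{1-t^2}&-t\end{pmatrix}.
$$
The {\it lines} have $P=0$ and $J=\pm1$.

Let $W$ be finite dimensional. A {\it star} is a tuple $x=(x_1,\dots,x_d)\in W^d$ of the form
$$
x_i=a+c_i,\qquad a\in PW,\quad c_i\in\ker P,\quad \sum_ic_i=0 .
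$$
We call $a$ its {\it centre}. The space $S(W)$ of stars is given the norm $|x|^2=|a|^2+\frac qd\sum|c_i|^2$. Let $\gamma$ and $\gamma_W$ be the standard Gaussian measures on $S(W)$ and $W$. Under $\gamma$, each $x_i$ has law $\gamma_W$, and for $i\ne j$ the covariance of $x_i$ and $x_j$ is
$$
Q=P-q^{-1}(1-P).
$$
Also $|x_j|^2\le|x|^2\le\sum_i|x_i|^2$.

For a family $m=(m_i)$ of $d$ signed measures on $W$, put $m^*_i=J_*m_{\bi}$. For a signed measure $\nu$ on $S(W)$, let $[\nu]=(\nu_i)$ be the family of its marginals, and put
$$
\partial\nu=[\nu]-[\nu]^* .
$$
A {\it star law} on $W$ is a probability $\nu$ on $S(W)$ with finite moments of all orders such that $\frac1d\sum\nu_i$ has mean $0$ and covariance $1$. It is {\it exact} if $\partial\nu=0$.

The set of star laws is convex and does not depend on $J$. We equip it with the $L^2$-Wasserstein metric $\rho$. Recall that $\rho^2$ is jointly convex, and that integrals of continuous functions of at most quadratic growth are $\rho$-continuous.

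The law $\gamma$ is exact for every $J$. If $W\subset\mathcal H\ominus\mathbb R$ is a finite dimensional submodule contained in all $L^p$, $p<\infty$, then the random vectors $x_i\in W$ defined by
\begin{equation}\label{rep}
\ip{x_i}{w}=w_i,\qquad w\in W,
\end{equation}
form a star, and its law is exact. Exact laws remain exact under
\begin{itemize}
\item[---] projection to a submodule;
\item[---] product with an exact law all of whose marginals have mean $0$;
\item[---] {\it smoothing} $\nu\mapsto\nu^\epsilon$, where $\nu^\epsilon$ is the law of $\sqrt{1-\epsilon}\,x+\sqrt\epsilon\,x'$ for independent $x\sim\nu$ and $x'\sim\gamma$.
\end{itemize}

A measure is {\it sub-Gaussian} if it integrates $e^{\alpha|x|^2}$ for some $\alpha>0$. A star law is {\it regular} if its density with respect to some dilate of $\gamma$ is bounded away from $0$ and $\infty$.

\section{Correction of almost exact laws}

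\begin{prop}\label{repair}
For each $\kappa<1$ there are $r$ and $C$, depending only on $d$ and $\kappa$, with the following property. Let $\dim W=N\ge1$ and $\|PJP\|\le\kappa$. Let $\nu$ be a star law on $W$, and put
$$
\delta(\nu)=\sum_i\int(1+|u|)^r\,d|(\partial\nu)_i|(u).
$$
Then there is an exact star law $\nu'$ with $\rho(\nu,\nu')^2\le CN^C\delta(\nu)$. If $\nu$ is sub-Gaussian, so is $\nu'$.
\end{prop}

\begin{proof}
Write $\delta=\delta(\nu)$. The constant $C$ may change from line to line.

{\it Step 1: attaching Gaussian stars.} Put $L=QJ$. We have $|Qw|^2=|w|^2-(1-q^{-2})|w-Pw|^2$. Hence, if $|w|=1$ and $|QJQw|\ge1-\eta$, then $|PJPw|\ge1-O(\sqrt\eta)$. So $\|L^2\|$ is bounded by a number less than $1$, and $\|L^n\|\le C\lambda^n$ with $\lambda=\lambda(d,\kappa)<1$. Fix an integer $r\ge3$ with $q\lambda^r<1$.

Let $K(u,\cdot)$ be the Gaussian measure on $W$ with mean $Lu$ and covariance $1-LL^*$. It is the $\gamma$-law of $x_j$ given $x_{\bi}=Ju$, for $j\ne\bi$. For a family $m$ put
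$$
\mathsf Sm=\sum_i\int\gamma(\,\cdot\mid x_{\bi}=Ju)\,dm_i(u),\qquad
(\mathsf Tm)_j=\sum_{i\ne\bar\jmath}\int K(u,\cdot)\,dm_i(u).
$$
Then $[\mathsf Sm]=m^*+\mathsf Tm$. By telescoping,
\begin{equation}\label{tel}
\partial\sum_{n\ge0}\mathsf S\mathsf T^nm=m^*-m
\end{equation}
whenever the total variations of $\mathsf T^nm$ are summable.

{\it Step 2: high orders.} For a measure $m$ on $W$, let $m^<$ be the measure that has the same moments of order $<r$ and whose $\gamma_W$-density is a polynomial of degree $<r$. This operation commutes with $J_*$ and with $K$, since both preserve the order of Hermite polynomials.

Fix $u$ and $n$, and put
$$
\Lambda=L^n,\qquad t=10N(1+|u|)\|\Lambda\|,\qquad \Phi(v)=e^{|v|^2/(10N)} .
$$
For complex $z$ with $|z|t\le1$ consider Mehler's kernel
$$
k_z(v)=\det(1-z^2\Lambda\Lambda^*)^{-1/2}
\exp\Bigl(\tfrac12|v|^2-\tfrac12\ip{(1-z^2\Lambda\Lambda^*)^{-1}(v-z\Lambda u)}{v-z\Lambda u}\Bigr),
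$$
with the bilinear extension of the inner product. Since $\|z\Lambda\|$ and $|z\Lambda u|$ are at most $1/(10N)$, we have $|k_z|\le C\Phi$. The $j$-th Taylor coefficient $k^{(j)}$ of $k_z$ is the Hermite component of order $j$ of $K^n(u,\cdot)$. By Cauchy's inequality,
\begin{equation}\label{meh}
|k^{(j)}|\le Ct^j\Phi .
\end{equation}
It follows that
\begin{equation}\label{two}
-Ct^r\Phi\gamma_W\le K^n(u,\cdot)-K^n(u,\cdot)^<\le Ct^r\bigl(\Phi\gamma_W+K^n(u,\cdot)\bigr).
\end{equation}
Indeed, for $t\le1/2$ we sum \eqref{meh} over $j\ge r$. For $t>1/2$ we sum it over $j<r$ and use that $K^n(u,\cdot)\ge0$.

Let $m$ be the positive part of $\partial\nu$, so that $\partial\nu=m-m^*$. Put
$$
\theta=\sum_{n\ge0}\mathsf S\mathsf T^n(m-m^<),\qquad \Psi(x)=e^{|x|^2/(10N)} .
$$
Each component of $\mathsf T^n(m-m^<)$ is a sum of $q^n$ measures of the form $K^n(m_i-m_i^<)$. Since $q\lambda^r<1$, inequality \eqref{two} shows that the series converges in total variation, with all its moments, and that
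\begin{equation}\label{low}
\theta\ge-CN^r\delta\,\Psi\gamma .
\end{equation}
It also shows that $|\theta|$ is sub-Gaussian if $\nu$ is. The moments of $\theta$ of order $<r$ vanish, and \eqref{tel} gives $\partial(\nu+\theta)=(\partial\nu)^<$.

{\it Step 3: low orders.} We claim that there is a polynomial $\varphi$ of degree $<r$ on $S(W)$ such that
$$
\partial(\varphi\gamma)=(\partial\nu)^<,\qquad \|\varphi\|_{L^2(\gamma)}\le CN^r\delta,
$$
and the moments of $\sum_i(\varphi\gamma)_i$ of order $\le2$ vanish. By \eqref{meh} with $n=0$, the densities of $(\partial\nu)^<$ have $L^2$-norm at most $CN^r\delta$. Let $f=(f_i)$ be their Hermite component of order $j$; then $f_i=-f_{\bi}\circ J$. It suffices to solve the equation for each $j$ with $\|\varphi\|\le C\|f\|$.

For $j=0$ we have $f=0$. For $j=1,2$ the normalization of $\nu$ gives $\sum_if_i=0$. On families with zero sum, $\mathsf T$ acts as $-K$ followed by a permutation of the colours. So $\|\mathsf T^nf\|\le C\lambda^n\|f\|$. By \eqref{tel}, $-\frac12\sum_n\mathsf S\mathsf T^n(f\gamma_W)$ is a solution, and its marginals have zero sum.

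Let $j\ge3$. We first check that $\partial$ maps the Hermite polynomials of order $j$ on $S(W)$ {\it onto} the families $f$ of order $j$ with $f_i=-f_{\bi}\circ J$. If such a family is orthogonal to the range, then $\sum_if_i(x_i)=0$ on $S(W)$. Take three distinct colours $i,i',i''$ and $w,w'\in\ker P$. Differentiate first along the direction which is $w$ in place $i$ and $-w$ in place $i'$, and then along the direction which is $w'$ in place $i$ and $-w'$ in place $i''$. We get $\partial_w\partial_{w'}f_i=0$. Since $f_i=-f_{\bi}\circ J$, the same holds for $w,w'\in J\ker P$. But $W=\ker P+J\ker P$, because $W$ is proper. Hence all third derivatives of $f_i$ vanish, and $f=0$.

Now decompose the Hermite polynomials of order $j$ according to their orders in the separate blocks of $W$. This decomposition is orthogonal, $\partial$ respects it, and each summand involves at most $j$ blocks. The parameters of these blocks range over a compact set. Therefore $\partial$ has a right inverse of norm at most $C$. The claim is proved.

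{\it Step 4: positivity.} Apply \eqref{meh} with $\Lambda=1$ in the space $S(W)$, whose dimension is at most $dN$. It gives $|\varphi(x)|\le CN^r(1+|x|)^r\|\varphi\|_{L^2(\gamma)}\le CN^C\delta\,\Psi(x)$. Together with \eqref{low}, this shows that
$$
\omega=\theta-\varphi\gamma+\epsilon\Psi\gamma\ge0\quad\text{for some }\epsilon\le CN^C\delta .
$$
The measure $\epsilon\Psi\gamma$ is a multiple of a dilate of $\gamma$. It has mass $\beta\le C\epsilon$ and variance $s=(1-\frac1{5N})^{-1}$. So $\partial(\nu+\omega)=0$, and $\frac1d\sum\omega_i$ has mass $\beta$, first moment $0$ and second moment $\beta s\cdot1$. Let $\nu'$ be the dilate of $(\nu+\omega)/(1+\beta)$ by the factor $\sqrt{(1+\beta)/(1+\beta s)}$. It is an exact star law, and $\rho(\nu,\nu')^2\le C\beta N$.
\end{proof}

\begin{cor}\label{control}
Let $\nu$ be an exact law on a proper module, and let $O$ be a neighbourhood of $\nu$. For every orthogonal involution $J'$ close enough to $J$, the set $O$ contains a regular law which is exact for $J'$.
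\end{cor}

\begin{proof}
We may assume that $O$ is open. Fix $\epsilon>0$ with $\nu^\epsilon\in O$. Condition $\nu$ on a large ball, and renormalize the mean and covariance of the average marginal. This preserves $S(W)$, because that mean lies in $PW$ and that covariance commutes with $P$. We obtain compactly supported star laws $\nu_{(n)}\to\nu$ whose moments of each order are bounded in $n$.

The densities of the marginals of $\nu_{(n)}^\epsilon$ converge locally uniformly to those of $\nu^\epsilon$. Hence $\delta(\nu_{(n)}^\epsilon)$, computed for $J'$, tends to $0$ as $n\to\infty$ and $J'\to J$. Proposition \ref{repair} now gives a sub-Gaussian law in $O$ which is exact for $J'$. After a slight smoothing, it is bounded by a multiple of a dilate of $\gamma$. Mix it with a small amount of that dilate and rescale.
\end{proof}

\section{A Markov process and its almost invariant subspaces}

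In this section $W\ne0$ is a proper module and $\nu$ is a regular exact law on it. Constants may depend on all the fixed data, but not on $k$, $m$, $n$. A quantity is {\it negligible} if it is $O(e^{-ck})$ for some $c>0$.

We attach a random star $x^g$ to each $g\in\Gamma$. The star $x^1$ has law $\nu$. Given $x^g$, the stars at the neighbours $gs_i$ farther from $1$ are drawn independently, with laws $\nu(\,\cdot\mid x_{\bi}=Jx_i^g)$. By exactness, the joint law of two adjacent stars does not depend on which is drawn first. So the process is invariant under left translations, and the maps $T_i:(x^g)_g\mapsto(x^{s_ig})_g$ form an action of $\Gamma$. Let $\mathcal H$ be its module. Formula \eqref{rep}, with $x=x^1$, embeds $W$ in $\mathcal H\ominus\mathbb R$ as a submodule. We regard $L^2(\nu)$ as a subspace of $P\mathcal H$.

An element of $\mathcal H$ is a function of the process and of an oriented edge $e$ from $1$ to $s_i$. By translation we may evaluate it on any oriented edge. Then $J$ reverses the edge, and the operator
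$$
U=q^{-1/2}J(dP-1)
$$
is $q^{-1/2}$ times the sum over the $q$ edges that continue it.

The {\it state} of the edge from $g$ to $gs_i$ is $(i,x^g_i)$. Let $\mathfrak F_n$ be the $\sigma$-algebra generated by the state of $e$ and by the stars at distance $<n$ from an endpoint of $e$. There are $2q^n$ {\it boundary edges}, obtained by continuing $e$ or its reverse $n$ times. Given $\mathfrak F_n$, the parts of the process beyond them are independent, and the law of each part depends only on the state of its boundary edge.

Let $\mathcal E=L^2(\mathfrak F_0)$; it is $J$-invariant. Let $\mathcal I$ consist of those functions of the colour and of the star at the end of $e$ which are orthogonal to $\mathcal E$. For $f\in\mathcal E$ write
$$
Uf=Rf+Df,\qquad Rf\in\mathcal E,\quad Df\in\mathcal I .
$$
Then
\begin{equation}\label{iter}
U^nf=R^nf+\sum_{j<n}U^{n-1-j}DR^jf .
\end{equation}
The operators $U$, $R$, $D$ are bounded in every $L^p$. Let $\mathcal V$ be the closed $PJP$-invariant subspace generated by $L^2(\nu)\ominus\mathbb R$.

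\begin{lem}\label{markov}
{\rm(a)} The spaces $\mathcal E$, $U^n\mathcal I$, $JU^n\mathcal I$, $n\ge0$, are mutually orthogonal. For $y\in\mathcal I$ we have $\|U^ny\|=\|y\|$ and $\|U^ny\|_p\le C_p\|y\|_p$, $2\le p<\infty$.

{\rm(b)} $R^2$ is compact, and for each $p<\infty$ some power of $R$ is bounded from $L^2$ to $L^p$.

{\rm(c)} There is $\lambda<1$ such that $\|q^{-n/2}U^nf\|\le C\lambda^n\|f\|$ for all $f\in(\mathcal E\oplus\mathcal I)\ominus\mathbb R$.

{\rm(d)} $\|PJP\restriction\mathcal V\|<1$.
\end{lem}

\begin{proof}
(a) The functions $U^ny$ and $JU^ny$ are $\mathfrak F_{n+1}$-measurable. They are normalized sums over the two halves of the set of boundary edges, and given $\mathfrak F_n$ all the terms are independent and centred. This gives the orthogonality and the equality of norms. The $L^p$-bound is the Marcinkiewicz--Zygmund inequality.

(b), (c) The operator $M=q^{-1/2}R$ is the transition operator of the state along a non-backtracking random path. Since $\nu$ is regular, its kernel and stationary measure lie between constant multiples of those for a dilate of $\gamma$. Up to scaling, the latter kernel is the product of the kernel $K$ of Section 2 and the non-backtracking chain on colours. Now $\|L^2\|<1$, so $K^2$ has a strictly positive square integrable density. The two-step colour matrix is also strictly positive. Hence $M^2$ is Hilbert--Schmidt with a strictly positive kernel, and its norm on $\mathcal E\ominus\mathbb R$ is less than $1$. With \eqref{iter} and (a) this gives (c). Since $\|L^n\|\to0$, Nelson's theorem gives the second part of (b).

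(d) The average over the sphere of radius $n$ is $\phi_n(PJP)$, where $\phi_0=1$, $\phi_1=t$ and $q\phi_{n+1}=dt\,\phi_n-\phi_{n-1}$. If $d|t|\le2\sqrt q$, then $|\phi_n(t)|\le(n+1)q^{-n/2}$. Otherwise the recurrence gives $\phi_{2n}(t)\ge\tau(t)^{2n}$, where $\tau(t)$ is the larger root of $q\tau^2-d|t|\tau+1$. Let $h\in L^2(\nu)\ominus\mathbb R$ have spectral measure $\sigma_h$. By (c),
$$
\int\phi_{n+1}\,d\sigma_h=\ip{h}{q^{-n/2}U^nJh}=O(\lambda^n).
$$
So $\sigma_h$ vanishes on the set where $\tau(t)>\max(\lambda,q^{-1/2})$. This set is a neighbourhood of $\pm1$ that does not depend on $h$.
\end{proof}

The next lemma places a given function in a subspace which is a submodule except in one direction. That direction depends essentially only on distant stars.

\begin{lem}\label{krylov}
For every $h_0$ in a dense subset of $L^2(\nu)$ there are $J$-invariant subspaces $W_k\subset\mathcal H\ominus\mathbb R$ of dimension $O(k)$ and unit vectors $z_k\in W_k$, $k\ge1$, such that:
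\begin{itemize}
\item[(i)] $W_k'=W_k\ominus\mathbb Rz_k$ is $P$-invariant and contains $W$ and $h_0-\int h_0\,d\nu$, and $PW_k'\subset\mathcal V$;
\item[(ii)] $\|\E(z_k\mid\mathfrak F_{\lfloor k/2\rfloor})\|$ is negligible;
\item[(iii)] for $w\in W_k$ and $m\ge0$ we have $w-\E(w\mid\mathfrak F_m)=U^mw^++JU^mw^-$, where $w^\pm\in\bigoplus_nU^n\mathcal I$ and $\|w\|_p+\|w^\pm\|_p\le C_pk\|w\|$ for all $p<\infty$.
\end{itemize}
\end{lem}

\begin{proof}
{\it Step 1: choice of $h_0$.} Let $\mathcal S\subset L^2(\nu)$ be the closed span of the functions that depend on a single $x_i$. It is a proper subspace. Indeed, by regularity we may check this for a Gaussian law. The projection of $\mathcal S$ to the Hermite polynomials of order $j$ then has dimension $O(j^{\dim W-1})$, whereas $\dim S(W)>\dim W$.

Let $h_0$ be any bounded function outside $\mathcal S$; such functions are dense. Let $h^\perp\ne0$ be its component orthogonal to $\mathcal S$. Then $Jh^\perp\in\mathcal I$. Moreover $Jh^\perp\perp D\mathcal E$, because for each colour $Df$ is an element of $\mathcal S$ evaluated at the end of $e$.

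{\it Step 2: removing a submodule.} Since $R^2$ is compact, $\mathcal E$ is the direct sum of $R$-invariant subspaces $\mathcal E_+$ and $\mathcal E_-$, where $\mathcal E_+$ is finite dimensional with eigenvalues of modulus $\ge1$, and $R^n\to0$ exponentially on $\mathcal E_-$. Put
$$
Z=\{f\in\mathcal E_+: DR^nf=0\text{ for all }n\ge0\}.
$$
Then $UZ=RZ=Z$, that is, $(dP-1)Z=JZ$. So $Z+JZ=Z+PZ$ is a submodule. Hence
$$
W_0=\mathbb R+W+Z+JZ\subset\mathcal E
$$
is a finite dimensional submodule. It lies in every $L^p$ by Lemma \ref{markov}(b).

Let $h$ be the component of $h_0$ orthogonal to $W_0$. Then $Ph=h$, the function $h$ lies in $L^2(\nu)$ and in every $L^p$, and the submodule generated by $h$ is orthogonal to $W_0$. Write $Jh=f+y$ with $f\in\mathcal E$ and $y\in\mathcal I$.

{\it Step 3: localized vectors.} The function
$$
F(z)=y+zD(1-zR)^{-1}f
$$
takes values in the complexification of $\mathcal I$ and is meromorphic on $\mathbb C$. It has no zeros, because $\ip{F(z)}{Jh^\perp}=\|h^\perp\|^2$. Let $b(z)=\sum b_lz^l$ be the real polynomial with $b_0=1$ whose zeros are the poles of $F$ in the closed unit disc, with their multiplicities. Then $Y(z)=b(z)F(z)=\sum Y_jz^j$ is holomorphic near the closed disc and has no zeros in it. By \eqref{iter},
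\begin{equation}\label{vn}
v_n:=\sum_{l\le n}b_lU^{n-l}Jh=f_n+\sum_{j\le n}U^{n-j}Y_j,
\qquad f_n:=\sum_{l\le n}b_lR^{n-l}f .
\end{equation}

For $n\ge\deg b$ we have $f_{n+1}=Rf_n$ and $Y_{n+1}=Df_n$. For these $n$ write $f_n=f_n^++f_n^-$ with $f_n^\pm\in\mathcal E_\pm$. The sequence $Df_n^+=Y_{n+1}-Df_n^-$ tends to $0$. It is a linear combination of sequences $n^l\zeta^n$ with $|\zeta|\ge1$, so it vanishes identically. Thus $f_n^+\in Z$. Since $v_n\perp Z$, we get $f_n\perp f_n^+$, and therefore $\|f_n^+\|\le\|f_n^-\|$. Hence $f_n\to0$ exponentially. By Lemma \ref{markov}(a),(b) there is $\vartheta<1$ such that
\begin{equation}\label{dec}
\|f_n\|_p+\|Y_n\|_p\le C_p\vartheta^n,\qquad \|v_n\|_p\le C_p .
\end{equation}

Finitely many scalar components of $Y$ have no common zero in the closed disc. By B\'ezout's identity there is $H(z)=\sum H_lz^l$, holomorphic near the closed disc, with $\ip{H(z)}{Y(z)}=1$ for the bilinear pairing. Consider a finite sum $w=\sum(c_nv_n+c_n'Jv_n)$. Its component in $U^m\mathcal I$ is $U^mX_m$, where $X_m=\sum_jc_{m+j}Y_j$. Therefore $c_m=\sum_l\ip{H_l}{X_{m+l}}$. The same argument applies to $Jw$, and we obtain
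\begin{equation}\label{riesz}
\sum_n(c_n^2+c_n'^2)\le C\|w\|^2 .
\end{equation}

{\it Step 4: the subspaces.} Put
$$
W_k=(W_0\ominus\mathbb R)\oplus\operatorname{span}\{v_n,Jv_n:n\le k\}.
$$
Let $W_k'$ be the same space with the generator $v_k$ omitted, and let $z_k$ be a unit vector of $W_k\ominus W_k'$. Since $JU=q^{-1/2}(dP-1)$, the second summand of $W_k'$ is spanned by $h$ and the vectors $U^nJh$, $PU^nJh$ with $n<k$. This gives (i). Property (iii) follows from \eqref{vn}--\eqref{riesz} and Lemma \ref{markov}(a).

Let $\mathsf G$ be the Gram matrix of the vectors $v_n,Jv_n$, $n\le k$. Its entries are $O(\vartheta^{|n-n'|})$, and $\|\mathsf G^{-1}\|\le C$ by \eqref{riesz}. For small $\alpha>0$, multiplying the entries by $e^{\pm\alpha(n-n')}$ changes $\mathsf G$ by $O(\alpha)$ in norm, uniformly in $k$. This operation is a conjugation, so the entries of $\mathsf G^{-1}$ are $O(e^{-\alpha|n-n'|})$ for some $\alpha>0$.

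Up to a bounded factor, the coefficients of $z_k$ form the column of $\mathsf G^{-1}$ that corresponds to $v_k$. Hence they are $O(e^{-\alpha(k-n)})$. By \eqref{vn} and \eqref{dec}, the conditional expectations of $v_n$ and $Jv_n$ given $\mathfrak F_m$ have norm $O(\min(1,\vartheta^{n-m}))$. This gives (ii).
\end{proof}

\section{Making a function almost affine}

If $W$ is a submodule of $\widehat W$, we regard functions on $S(W)$ as functions on $S(\widehat W)$ via the orthogonal projection.

\begin{prop}\label{capture}
Let $\nu$ be an exact law on a proper module $W\ne0$, and let $O$ be an open neighbourhood of $\nu$. Let $\psi$ be a bounded continuous function on $S(W)$, and let $\eta>0$. Then there are a proper module $\widehat W\supset W$, an exact law $\widehat\nu$ on $\widehat W$ whose projection to $W$ lies in $O$, a constant $c$ and a vector $\xi\in P\widehat W$ such that
$$
\int|\psi(x)-c-\ip a\xi|^2\,d\widehat\nu(x)<\eta .
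$$
\end{prop}

\begin{proof}
By Corollary \ref{control} we may assume that $\nu$ is regular. Choose $h_0$ as in Lemma \ref{krylov} with $\|\psi-h_0\|^2<\eta$. Put $c=\int h_0\,d\nu$ and $\xi=h_0-c$.

Make $W_k$ a module by keeping $J$, keeping $P$ on $W_k'$ and letting the projection vanish on $z=z_k$. By Lemmas \ref{krylov}(i) and \ref{markov}(d), these modules satisfy $\|PJP\|\le\kappa$ with $\kappa<1$ independent of $k$.

Define random vectors $u_i\in W_k$ by $\ip{u_i}{w}=w_i$, as in \eqref{rep}. The law of $u_{\bi}$ is that of $Ju_i$. By Lemma \ref{krylov}(iii), each moment of $|u_i|$ grows at most polynomially in $k$. The projections $u_i'$ of $u_i$ to $W_k'$ form a star. Let $(\zeta_iz)_i$ be an independent standard Gaussian element of $S(\mathbb Rz)$, and let $\nu_{(k)}$ be the law of $(u_i'+\zeta_iz)_i$. This is a star law on $W_k$.

Under $\nu_{(k)}$, the projection to $W$ has law $\nu$, and $c+\ip a\xi=h_0$. Under $\nu_{(k)}^\epsilon$, the joint law of this projection and of $\ip a\xi$ does not depend on $k$. Fix $\epsilon>0$ so small that $\nu_{(k)}^\epsilon$ has the two properties required of $\widehat\nu$. By Proposition \ref{repair}, it now suffices to show that $\delta(\nu_{(k)}^\epsilon)$ is negligible.

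Let $\mu_i$ be the law of $\sqrt{1-\epsilon}\,u_i+\sqrt\epsilon\,v$, where $v\sim\gamma_W$ is an independent standard Gaussian vector in $W_k$. Then $\mu_{\bi}=J_*\mu_i$. By the Cauchy--Schwarz inequality and the moment bounds, we only need to prove that
\begin{equation}\label{tv}
\|\mu_i-(\nu_{(k)}^\epsilon)_i\|_{TV}\ \text{ is negligible.}
\end{equation}

Fix the colour $i$; this changes norms in $\mathcal H$ by bounded factors only. Put $m=\lfloor k/2\rfloor$ and $\alpha=\E(u_i\mid\mathfrak F_m)$. By Lemma \ref{krylov}(iii),
$$
u_i=\alpha+\sum_{e'}\beta_{e'},\qquad \ip{\beta_{e'}}{w}=q^{-m/2}w^\pm(e'),
$$
where $e'$ runs over the $2q^m$ boundary edges and the sign depends on the side of $e'$. Given $\mathfrak F_m$, the vectors $\beta_{e'}$ are independent and centred. The sum $\sum\E|\beta_{e'}|^3\le Ck^Cq^{-m/2}$ is negligible.

Let $\Xi$ be the conditional covariance of $\sum\beta_{e'}$. For $w,\tilde w\in W_k$,
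$$
\ip{\Xi w}{\tilde w}=q^{-m/2}U^m\,\E(w^+\tilde w^+\mid\mathfrak F_0)+q^{-m/2}JU^m\,\E(w^-\tilde w^-\mid\mathfrak F_0).
$$
Define a non-random operator $\bar\Xi$ on $W_k$ by $\ip{\bar\Xi w}{\tilde w}=\ip{w-\E(w\mid\mathfrak F_m)}{\tilde w}$. By Lemmas \ref{markov}(c) and \ref{krylov}(iii), the expected trace norm of $\Xi-\bar\Xi$ is negligible. By Lemma \ref{krylov}(ii), so are $\E|\ip\alpha z|$ and $|\bar\Xi z-z|$.

Let $\chi$ be a Borel function on $W_k$ with $|\chi|\le1$, and put $\tilde\chi(u)=\E\chi(\sqrt{1-\epsilon}\,u+\sqrt\epsilon\,v)$. The first three derivatives of $\tilde\chi$, as multilinear forms, are bounded by a constant depending only on $\epsilon$. We make three changes in $\E\tilde\chi(u_i)=\int\chi\,d\mu_i$.
\begin{itemize}
\item[---] Conditionally on $\mathfrak F_m$, replace the $\beta_{e'}$ one by one with centred Gaussian vectors of the same covariance. By Taylor's formula the error is at most $C\sum\E|\beta_{e'}|^3$.
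\item[---] Replace the covariance $\Xi$ of the resulting Gaussian vector with the direct sum of the compression of $\bar\Xi$ to $W_k'$ and the identity on $\mathbb Rz$. By linear interpolation of covariances, the error is at most $C$ times the expected trace norm of the change.
\item[---] Replace $\alpha$ with its projection to $W_k'$. The error is at most $C\,\E|\ip\alpha z|$.
\end{itemize}
All three errors are negligible, uniformly in $\chi$. So $\mu_i$ is at negligible distance in total variation from the product of some law on $W_k'$ with the standard Gaussian law on $\mathbb Rz$. Projecting to $W_k'$, we see that the first factor may be taken to be the marginal of $\mu_i$. That product is $(\nu_{(k)}^\epsilon)_i$, and \eqref{tv} follows.
\end{proof}

\section{Actions with prescribed spectrum}

By the spectral theorem, $A/d$ is the complexification of a self-adjoint operator $B$ on a real Hilbert space $V$. Decompose $V=\bigoplus_nV_n$ into cyclic subspaces. We arrange that each $V_n$ either is an eigenline or has continuous spectral type carried by a compact nowhere dense subset of $(-1,1)$. This is possible by inner regularity, applied to the irrationals in $(-1,1)$. Since the spectrum of $B$ is $[-1,1]$,
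\begin{equation}\label{full}
\text{every open interval in $(-1,1)$ meets the spectra of infinitely many $V_n$.}
\end{equation}
Consider the module $\mathbf W=V\oplus V\oplus\ell^2\oplus\ell^2$, where $P$ is the projection to the first summand and
$$
J=\begin{pmatrix}B&\sqrt{1-B^2}\\ \sqrt{1-B^2}&-B\end{pmatrix}\oplus1\oplus(-1).
$$

A {\it frame} $\mathcal F$ consists of finitely many standard basis vectors of the two copies of $\ell^2$, and of a finite non-empty set of unit vectors $\xi\in\bigcup_nV_n$ whose cyclic subspaces are mutually orthogonal. Let $\sigma_\xi$ be the spectral measure of $\xi$, and put $\Sigma_{\mathcal F}=\prod_\xi\operatorname{supp}\sigma_\xi$.

Let $W_{\mathcal F}\subset\mathbf W$ be spanned by the chosen basis vectors and by the planes $\mathbb R\xi\oplus\mathbb R\xi$. For $t=(t_\xi)\in\Sigma_{\mathcal F}$, give the plane of $\xi$ the parameter $t_\xi$, and keep $J$ on the basis vectors. This defines an involution $J_t$ which makes $W_{\mathcal F}$ a proper module. Since the cyclic subspaces are orthogonal,
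\begin{equation}\label{mesh}
\|(J-J_t)\restriction W_{\mathcal F}\|\to0\quad\text{as}\quad
\operatorname{mesh}\mathcal F:=\max_\xi\operatorname{diam}\operatorname{supp}\sigma_\xi\to0 .
\end{equation}

A pair $(\mathcal F,O)$ is {\it admissible} if $O$ is an open convex set of star laws on $W_{\mathcal F}$ which contains a $J_t$-exact law for every $t\in\Sigma_{\mathcal F}$. An admissible pair $(\mathcal F',O')$ {\it extends} $(\mathcal F,O)$ if $W_{\mathcal F}\subset W_{\mathcal F'}$ and $O'$ projects into $O$.

\subsection*{Gluing}
Let $\mathcal F$ be a frame. Suppose that for each $t\in\Sigma_{\mathcal F}$ we are given a proper module
$$
W^t=(W_{\mathcal F},J_t)\oplus\widetilde W^t,
$$
an exact law $\nu^t$ on it and a neighbourhood $O^t$ of $\nu^t$. By Corollary \ref{control}, $O^t$ contains an exact law whenever the parameters of the two summands are moved within certain open boxes $I^t\ni t$ and $\widetilde I^t$. We may take these boxes as small as we please.

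By compactness, we can cut each $\operatorname{supp}\sigma_\xi$ into finitely many Borel pieces so that the closure of each product of pieces lies in some $I^t$. List the products of positive $\bigotimes_\xi\sigma_\xi$-measure as $C_l$. Let $p_l$ be their measures, and choose $t_l$ with $\overline{C_l}\subset I^{t_l}$. We form a new frame $\mathcal F'$ as follows.
\begin{itemize}
\item[---] Keep the basis vectors and the eigenvectors of $\mathcal F$. Call their blocks {\it shared}.
\item[---] If $\sigma_\xi$ is continuous, partition its support mod $0$ into sets $E_{\xi,l}$ of measure $p_l$, with $E_{\xi,l}$ inside the $\xi$-side of $C_l$. Replace $\xi$ with the vectors $p_l^{-1/2}1_{E_{\xi,l}}(B)\xi$. Assign the $l$-th of them to the plane of $\xi$ in $W^{t_l}$.
\item[---] To each plane of $\widetilde W^{t_l}$ assign a unit vector, from a hitherto unused $V_n$, whose spectral support lies in the corresponding side of $\widetilde I^{t_l}$. This is possible by \eqref{full}. To each line of $\widetilde W^{t_l}$ assign an unused basis vector of the same sign.
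\end{itemize}
Then $W_{\mathcal F}\subset W_{\mathcal F'}$. Let $\Lambda_l:W^{t_l}\to W_{\mathcal F'}$ be the identity on the shared blocks. On every other block, let it be $p_l^{-1/2}$ times the natural isometry onto the assigned block. The maps $\Lambda_l$ commute with $P$ and have three properties.
\begin{itemize}
\item[(G1)] For every $t'\in\Sigma_{\mathcal F'}$ there are $\nu^{(l)}\in O^{t_l}$ such that $\sum_lp_l(\Lambda_l)_*\nu^{(l)}$ is a $J_{t'}$-exact star law.
\item[(G2)] $\Lambda_l$ followed by the projection to $W_{\mathcal F}$ is the projection of $W^{t_l}$ to $W_{\mathcal F}$.
\item[(G3)] If vectors $\xi_l\in PW^{t_l}$ have the same component in the shared blocks, then there is $\xi'\in PW_{\mathcal F'}$ with $\Lambda_l^*\xi'=\xi_l$ for all $l$.
\end{itemize}
For (G1), give each plane of $W^{t_l}$ the parameter that $t'$ gives to its image, and choose $\nu^{(l)}\in O^{t_l}$ exact for these parameters. The mixture is normalized because $\sum p_l\Lambda_l\Lambda_l^*=1$. Property (G2) holds because $\ip{p_l^{-1}1_{E_{\xi,l}}(B)\xi}{\xi}=1$. Property (G3) holds because the images of the non-shared blocks are mutually orthogonal.

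\subsection*{Four extensions}
To obtain freeness we need one more family of laws. Let $\Gamma'$ be a finite quotient of $\Gamma$ with more than two elements, with the action $v\mapsto vs_i$. In the module of this action, let $W_{\Gamma'}$ be generated by the eigenfunctions of $\Delta$ with eigenvalues other than $\pm d$. It is proper. By \eqref{rep} it carries an exact law $\nu_{\Gamma'}$, supported on stars $x(v)$, $v\in\Gamma'$. These stars have distinct centres, they satisfy $Jx_i(v)=x_{\bi}(vs_i)$, and each marginal of $\nu_{\Gamma'}$ has mean $0$.

\begin{lem}\label{ext}
Let $(\mathcal F,O)$ be admissible and let $\eta>0$. For each of the following requirements there is an extension $(\mathcal F',O')$ that meets it.
\begin{itemize}
\item[(a)] Given $n$, the cyclic subspaces of $\mathcal F'$ span a space containing $V_n$, and $\mathcal F'$ contains the $n$-th basis vectors of both copies of $\ell^2$.
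\item[(b)] We have $\operatorname{mesh}\mathcal F'<\eta$, the projection of $O'$ to $W_{\mathcal F}$ has diameter at most $2\eta$, and $\mathcal F'$ has the same eigenvectors as $\mathcal F$.
\item[(c)] Given a bounded Lipschitz function $\psi$ on $S(W_{\mathcal F})$, there are $c$ and $\xi'\in PW_{\mathcal F'}$ such that $\int|\psi-c-\ip a{\xi'}|^2d\nu'<2\eta$ for all $\nu'\in O'$.
\item[(d)] Given $\Gamma'$, there is an isometry $\Theta:W_{\Gamma'}\to W_{\mathcal F'}\subset\mathbf W$, commuting with $P$, such that $\|J\Theta-\Theta J\|<\eta$ and $\int\operatorname{dist}(\Theta^*x,\operatorname{supp}\nu_{\Gamma'})^2d\nu'<\eta$ for all $\nu'\in O'$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Add the two basis vectors, and a unit cyclic vector of the part of $V_n$ that is not yet spanned, if this part is non-zero. Let $O'$ be the preimage of $O$. Products with Gaussian laws show that the pair is admissible.

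In the other three cases we glue, with $O^t$ chosen so that it projects into $O$. By (G2) and convexity, the mixtures in (G1) then project into $O$. The set $O'$ will be the preimage of $O$, intersected with one more open convex set that contains these mixtures.

(b) Take $\widetilde W^t=0$ and a $J_t$-exact $\nu^t\in O$. Take $O^t$ inside the open $\eta$-ball around $\nu^t$, and use small boxes. The extra condition is that the projection to $W_{\mathcal F}$ lies in the open $\eta$-ball around $\sum p_l\nu^{t_l}$. The mixtures satisfy it by convexity of $\rho^2$.

(c) Let $\mathbf c(\nu)$ be the vector formed by $\int\psi\,d\nu$ and by the numbers $\int\psi\ip a\xi\,d\nu$, where $\xi$ runs over the eigenvectors of $\mathcal F$. After applying (b), we may assume that $|\mathbf c(\nu)-\mathbf c|^2<\eta$ on $O$ for a fixed vector $\mathbf c$.

For each $t$, apply Proposition \ref{capture} to a $J_t$-exact law in $O$. Call the resulting module and law $W^t$ and $\nu^t$. The function $1$ and the coordinates of the centre are orthonormal in $L^2(\nu^t)$. In the orthogonal projection of $\psi$ to their span, replace the coefficients $\mathbf c(\nu^t)$ with $\mathbf c$. We obtain $c$ and $\xi^t\in PW^t$ with
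$$
\int|\psi-c-\ip a{\xi^t}|^2\,d\nu^t<2\eta,
$$
where neither $c$ nor the shared component of $\xi^t$ depends on $t$. Choose $O^t$ so that this inequality holds on it, and glue. Take $\xi'$ from (G3). The inequality in (c) is the extra condition.

(d) Take $\widetilde W^t=W_{\Gamma'}$, and let $\nu^t$ be the product of a $J_t$-exact law in $O$ with $\nu_{\Gamma'}$. Choose $O^t$ so that on it the mean squared distance from the $W_{\Gamma'}$-component of the star to $\operatorname{supp}\nu_{\Gamma'}$ is less than $\eta$. Put $\Theta=\sum_lp_l\Lambda_l\restriction W_{\Gamma'}$. This is an isometry, and $\Theta^*\Lambda_l$ is the projection to $W_{\Gamma'}$. If the boxes $\widetilde I^t$ are small enough, then $\|J\Theta-\Theta J\|<\eta$. The integral inequality in (d) is the extra condition.
\end{proof}

\begin{proof}[Proof of Main Theorem {\rm(i)}]
Start with any frame and the set of all star laws on it. This pair is admissible because of $\gamma$. Build a chain of extensions $(\mathcal F_n,O_n)$ by Lemma \ref{ext}, performing countably many tasks in a diagonal order:
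\begin{itemize}
\item[---] (a) for every $n$;
\item[---] (b) infinitely often, with $\eta\to0$;
\item[---] (c) with arbitrarily small $\eta$, for every $m$ and every $\psi$ in a countable set of Lipschitz functions that is uniformly dense in $C_c(S(W_{\mathcal F_m}))$;
\item[---] (d) with arbitrarily small $\eta$, for every $\Gamma'$.
\end{itemize}
Pass to the subsequence of pairs produced by (b), so that $\operatorname{mesh}\mathcal F_n\to0$. The closed span of the vectors $\xi$ of all frames is then $B$-invariant, so by (a) it is $V$. Thus $\bigcup_nW_{\mathcal F_n}$ is dense in $\mathbf W$.

Choose $t_n\in\Sigma_{\mathcal F_n}$ and a $J_{t_n}$-exact law in $O_n$. For each $m$, the projections of these laws to $W_{\mathcal F_m}$ form a $\rho$-Cauchy sequence. The limits are consistent probability measures with finite second moments. Let $(X,\mu)$ be their inverse limit.

On $X$ we have random variables $x_i(w)$, linear in $w$, with mean $0$ on average over $i$ and with $\frac1d\sum_i\|x_i(w)\|^2=|w|^2$. They extend by continuity to all $w\in\mathbf W$. For $\xi\in V=P\mathbf W$ the variable $a(\xi)=x_i(\xi)$ does not depend on $i$, and $\sum_ix_i(w)=d\,a(Pw)$. By \eqref{mesh} and the uniform $L^2$-bound, exactness passes to the limit:
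\begin{equation}\label{law}
(x_{\bi}(w))_{w\in\mathbf W}\ \text{ and }\ (x_i(Jw))_{w\in\mathbf W}\ \text{ have the same law.}
\end{equation}

The inequalities in (c) and (d) pass to the limit in non-strict form. The functions $\psi$ are dense in the real space $L^2(X,\mu)$, so (c) gives
\begin{equation}\label{span}
L^2(X,\mu)=\mathbb R\oplus a(V).
\end{equation}
In particular, each of the two families in \eqref{law} generates the whole $\sigma$-algebra. Hence there is a unique automorphism $T_i$ of $(X,\mu)$ such that
\begin{equation}\label{Ti}
x_{\bi}(w)\circ T_i=x_i(Jw),\qquad w\in\mathbf W .
\end{equation}
Since $J^2=1$, we have $T_{\bi}=T_i^{-1}$. For $\xi\in V$,
$$
\Delta a(\xi)=\sum_ix_i(J\xi)=d\,a(PJ\xi)=a(dB\xi).
$$
By \eqref{span}, the isometry $a$ is a unitary equivalence between $A$ and $\Delta\restriction L^2_0(X,\mu)$. The action is ergodic because $d$ is not an eigenvalue of $A$.

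It remains to check freeness. Let $s_{i_1}\cdots s_{i_n}\ne1$. As $\Gamma$ is residually finite, this element is non-trivial in some $\Gamma'$. Take $\Theta$ from (d), let $y$ be the random star $\Theta^*x\in S(W_{\Gamma'})$, and let $v\in\Gamma'$ be such that $x(v)$ is nearest to $y$. By \eqref{Ti}, $\|y_{\bi}\circ T_i-Jy_i\|_{L^2}=O(\eta)$. The stars $x(v)$ have distinct centres. Hence $v\circ T_i=vs_i$ outside a set whose measure tends to $0$ with $\eta$. Therefore $T_{i_n}\cdots T_{i_1}$ has almost no fixed points.
\end{proof}

\begin{proof}[Proof of Main Theorem {\rm(ii)}]
We use the following facts from \cite{Ol} and \cite[Chapters II, III]{FN}. Let $\mathbb K$ be the stabilizer of a vertex. In any unitary representation of $\mathbb G$, the vectors fixed by the stabilizer of an oriented edge form a complex module. Here $P$ is the average over $\mathbb K$ and $J$ comes from a reversal of the edge. The subrepresentation generated by the $\mathbb K$-fixed vectors is determined up to equivalence by the operator $d\,PJP$ on those vectors. It is the corresponding direct integral of spherical representations, and the parameters $\pm d$ give the two one-dimensional ones.

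The orthogonal complement is a direct sum of discrete series representations. Two of these are {\it special}, and their modules are the two lines. The others are {\it cuspidal}: their modules are zero, and they have compactly supported matrix coefficients. The coefficients of all infinite dimensional irreducible representations vanish at infinity.

Let $A$ be the operator $d\,PJP$ on the $\mathbb K$-fixed vectors of $\pi$. It satisfies the hypotheses of (i). The group $\Gamma$ acts simply transitively on the vertices, so it is a cocompact lattice in $\mathbb G$. Induce the action constructed above from $\Gamma$ to $\mathbb G$. We get a free probability preserving action on $\mathbb K\times X$, whose module is the complexification of the module $\mathcal H$ of the $\Gamma$-action. By (i), its Koopman representation has the same spherical part as $\pi$.

By \eqref{Ti}, the map $w\mapsto(x_i(w))_i$ embeds $\mathbf W$ in $\mathcal H$ as a submodule. So both special representations occur with infinite multiplicity.

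Consider a cuspidal representation. A suitably normalized compactly supported coefficient is a self-adjoint convolution idempotent $\mathsf e$, and the multiplicity in question is the rank of $\mathsf e$ in the Koopman representation. Let $C\subset\mathbb G$ be a large compact open set. By freeness there is $X_0\subset X$ of positive measure on which the action map $C\times X_0\to\mathbb K\times X$ is injective. The functions $\mathsf e\otimes f$, $f\in L^2(X_0)$, are then fixed by $\mathsf e$. So the rank is infinite.

Thus the Koopman representation is equivalent to $\pi$. Its coefficients vanish at infinity by dominated convergence, so the action is mixing.
\end{proof}

\section{Concluding remarks}

\begin{enumerate}
\item The paper gives nothing new for a single transformation. For $d=2$ the operator $L$ of Section 2 is orthogonal, and the sums in Section 4 have only two terms. Thus both main steps fail, in agreement with \cite{FS}.
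\item Full support is a real hypothesis. For a free action of $\Gamma$ the essential spectrum of $\Delta$ contains $[-2\sqrt q,2\sqrt q]$, and for Bernoulli actions it is no larger. Our corrections and mixtures do not preserve a spectral gap. We do not know whether (i) holds for every $A$ with $\|A\|<d$ whose essential spectrum contains this interval.
\item In (ii), infinite multiplicity of the cuspidal representations is forced by freeness, by the argument at the end of Section 5 applied to a cross-section. We do not know which finite multiplicities the two special representations can have. One of them counts square integrable circulations on the orbit graph; compare Kun's treeings without bounded circulations \cite{Ku}.
\item For a prime $p\equiv1\pmod4$, the group $PGL_2(\mathbb Q_p)$ contains a free lattice that acts simply transitively on the vertices of its tree \cite{LPS}. Inducing as above, we see that the Hecke operator $T_p$ of a free ergodic action of this group can be any operator as in (i), with $d=p+1$. It would be interesting to prescribe the rest of the Koopman representation, and to treat $PSL_2(\mathbb R)$.
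\end{enumerate}

\end{document}
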